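\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newcommand{\A}{\mathbf A}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\begin{document}

\title{Poles of Tensor Product $L$-Functions on Metaplectic Covering Groups of $GL_r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ and $\tau$ be cuspidal representations of metaplectic covers of general linear groups. We prove, in all ranks and with no local condition on the representations, that $L^S(\pi\times\tau,s)$ is entire unless $\pi$ is dual to $\tau$, and we locate the possible poles in the remaining case. Ginzburg and Kaplan obtained statements of this kind assuming the existence of the residual representations of Suzuki. On Savin's cover we prove that these exist, and that multiplicity one holds. In the last subsection we remove the restriction $r<nm$ from Ginzburg's unramified identity.
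\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a number field with adele ring $\A$, and let $n\ge2$. Put $N=n$ if $n$ is odd and $N=2n$ if $n$ is even. We assume that $\mu_N\subset F$. We consider the $n$-fold covers $GL_r^{(n)}(\A)$ of Kazhdan and Patterson \cite{KP}, and Savin's cover $G_r$, which is recalled in Section \ref{not}. Cuspidal representations are always genuine, irreducible, and trivial on the positive real scalars.

Let $\pi$ and $\tau$ be cuspidal, of ranks $r$ and $m$. Let $S$ be a finite set of places containing the archimedean places, the divisors of $n$, and the places where $\pi$ or $\tau$ ramifies. For $v\notin S$, the Satake parameter $A_v(\pi)$ is the multiset of the values of the $r$ inducing characters at the $n$-th power of a uniformizer. Put
\begin{equation}\label{L}
L^S(\pi\times\tau,s)=\prod_{v\notin S}\ \prod_{\alpha\in A_v(\pi),\ \beta\in A_v(\tau)}(1-\alpha\beta q_v^{-s})^{-1}.
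\end{equation}
We write $\widehat\tau$ for the twist of $\tau$ by $g\mapsto{}^tg^{-1}$. Its parameters are $A_v(\tau)^{-1}$.

For linear groups, \eqref{L} is entire unless $\pi=\widehat\tau$, and then it has a simple pole at $s=1$. See \cite{JS,MW1}. The proofs depend on the uniqueness of Whittaker models, which fails on covers. Following Bump and Hoffstein \cite{BH} and Bump and Friedberg \cite{BF}, Suzuki \cite{S} proposed to replace $\tau$ by a representation $\epsilon(\tau)$ of $GL_{nm}^{(n)}$ whose unramified components have a unique normalized spherical Whittaker function $W_\tau$. The main theorem of Ginzburg \cite{G2} is the following local identity. If $r<nm$, and $\tau$ is in general position, then every normalized spherical Whittaker function $W_\pi$ satisfies
\begin{equation}\label{gin}
\int\limits_{V_r\backslash GL_r}W_\pi(g)\overline W_\tau\begin{pmatrix}g&\\&I_{nm-r}\end{pmatrix}|g|^{s-\frac{nm-r}2}dg=L\Big(\pi\times\tau,ns-\frac{n-1}2\Big).
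\end{equation}
Here $V_r$ is the upper unipotent subgroup. From this he deduces, for $r\le m$, that \eqref{L} has poles at most at $s=0,1$, \emph{provided that $\epsilon(\tau)$ exists globally}. Its existence requires a pole of $L^S(\tau\times\widehat\tau,s)$ at $s=1$.

Kaplan \cite{K1,K2} later developed integrals and local factors on $G_r$. For $n\ge2$ and $m\ge2$ his results are also conditional. Unconditionally, one knows the meromorphic continuation \cite{Ga1} and the case $m=1$ \cite{G1,K2}. The trace formula gives a lift to the linear group in rank two \cite{F}, under local conditions on the representation \cite{FK}, and under an assumption on $n$ \cite{Me}.

Write $[l]_\eta$ for the multiset $\{q_v^{\eta(l-1)/2},q_v^{\eta(l-3)/2},\dots,q_v^{-\eta(l-1)/2}\}$. Our main result is

\begin{theorem}\label{th1}
Let $\pi$ and $\tau$ be cuspidal representations of $G_r$ and $G_m$, with $r,m$ arbitrary.
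\begin{enumerate}
\item There is a positive integer $k$, dividing both $m$ and $n$, such that for every $v\notin S$ we have $A_v(\tau)=A_v'\otimes[k]_1$, where $q_v^{-1/2}<|\alpha|<q_v^{1/2}$ for all $\alpha\in A'_v$.
\item If $\pi\not\cong\widehat\tau$, then $L^S(\pi\times\tau,s)$ is entire.
\item $L^S(\tau\times\widehat\tau,s)$ converges absolutely for $\Re s>k$ and has a simple pole at $s=k$. Any other pole is simple and is an integer between $1-k$ and $k-1$.
\item If $A_v(\pi)=A_v(\tau)$ for almost all $v$, then $\pi$ and $\tau$ are the same space of cusp forms.
\end{enumerate}
Parts (1)--(3) also hold on every Kazhdan--Patterson cover, for all sufficiently large $S$. There $\pi\cong\widehat\tau$ is to be read as equality of almost all parameters.
\end{theorem}

In particular $k=1$ if $\gcd(m,n)=1$, or if one unramified component of $\tau$ is tempered. The only possible poles are then $0$ and $1$. The integer $k$ cannot be omitted, since the cuspidal theta representations of \cite{GP} have $k=m=n=2$.

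The residual case of Suzuki's conjecture holds in the following form.

\begin{theorem}\label{th2}
Let $\tau$ be a cuspidal representation of $G_m$, and put $l=n/k$. The Eisenstein series on $G_{lm}$ induced from $\tau|\cdot|^{s_1}\otimes\dots\otimes\tau|\cdot|^{s_l}$ has a nonzero square integrable residue at the point $\sum s_i=0$, $n(s_i-s_{i+1})=k$. The residue contains an irreducible globally generic representation $\epsilon(\tau)$. For $v\notin S$, the component $\epsilon(\tau)_v$ is induced from $m/k$ theta representations of rank $n$, and has a unique Whittaker model.
\end{theorem}

The local identity also holds in the whole range.

\begin{theorem}\label{th3}
In the setting of \eqref{gin}, suppose that $r\ge nm$. Then the right hand side of \eqref{gin} equals
\[
\int\limits_{V_{nm}\backslash GL_{nm}}W_\pi\begin{pmatrix}g&\\&I_{r-nm}\end{pmatrix}\overline W_\tau(g)|g|^{s-\frac{r-nm}2}dg,
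\]
where for $r=nm$ we integrate only over those $g$ whose last row is integral.
\end{theorem}

We do not construct the Shimura lift. We also do not prove the other case of Suzuki's conjecture, which concerns linear cuspidal representations outside the image of that lift.

The proof of Theorem \ref{th1} goes as follows. By positivity, $L^S(\tau\times\widehat\tau,s)$ has a pole at some $\sigma>0$. In Section \ref{res} we use this pole to prove multiplicity one and to construct residual representations. As in the appendix of \cite{MW1}, the residues control the poles of $L$-functions. Their unitarity forces $\sigma$ to be rational. The main difficulty is to show that $\sigma$ is an integer. In Section \ref{fam} we construct many cuspidal representations with $\sigma=1$. Assuming that $\sigma(\tau)$ is not an integer, we then estimate a sum $I$ over this family in two ways. Section \ref{first} gives a lower bound from the functional equation. Section \ref{second} gives a smaller upper bound from a large sieve in the manner of Duke and Kowalski \cite{DK}. The proofs are completed in Section \ref{last}.

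\section{Notations}\label{not}

The group $G_r$ is the preimage of the Siegel Levi subgroup in the $N$-fold Matsumoto cover of $Sp_{2r}(\A)$. See \cite{K1} for the following properties. The cover splits over $GL_r(F)$, over unipotent subgroups, and over $GL_r(\mathcal O_v)$ for $v\nmid n$. Since $N\ge3$, all archimedean places are complex, and it splits there too. Let $d$ be the number of these places. The blocks of a Levi subgroup commute in $G_r$, and Weyl elements permute their covers in the natural way. The cocycle on the torus is $\prod(t_i,t'_i)_N^{-1}$. It is trivial on $n$-th powers, whose preimage is the center of the covering torus.

We regard a cuspidal representation as a space of functions. Representations of different ranks are called orthogonal. Put $\pi[s]=\pi\otimes|\det|^{s/n}$, which has parameters $q_v^{-s}A_v(\pi)$. We write $s=x+it$ and
\[
L(s,\pi,\tau)=L^S(\pi\times\widehat\tau,s),\qquad c(s)=c(s,\pi,\tau)=L(s,\pi,\tau)/L(s+1,\pi,\tau).
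\]
Let $M(s)$ be the standard intertwining operator on the representation induced from $\pi[s]\otimes\tau$, and let $M_v(s)$ be its local components. Define the scalar $j_v(s)$ by $M_v(-\bar s)^*M_v(s)=j_v(s)$.

At a complex place, $\pi_v$ is the constituent containing the lowest $K$-type in a principal series with characters $(z/|z|)^{\kappa_i}|z|_v^{\nu_i}$. Let $\|\pi\|$ be the maximum of $|\nu_i|+|\kappa_i|$ over $i$ and $v$. Write $\kappa'_j,\nu'_j$ for the parameters of $\tau_v$.

For Eisenstein series on covers we use \cite{MW2}. The next Proposition collects known facts.

\begin{proposition}\label{facts}
(a) For $v\nmid n$, the parameter of a unitary unramified representation is stable under $\alpha\mapsto\bar\alpha^{-1}$. It is a union of multisets $\zeta q_v^\beta[l]_1$ with $|\zeta|=1$ and $-\frac12<\beta<\frac12$.

(b) On vectors unramified outside $S$ we have $M(s)=c(s)\bigotimes_{v\in S}M_v(s)$. The functions $c$ and $L$ are meromorphic, and
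\begin{equation}\label{fe}
c(s)\,\overline{c(-\bar s)}=\prod_{v\in S}j_v(s)^{-1}.
\end{equation}

(c) Let $0\le x\le C$. If $\pi\perp\tau$, then $\|M(s)\|\ll1$. If $\pi=\tau$, then $\|M(s)\|\ll1+|t|^{-1}$. The constants do not depend on $\pi,\tau$.

(d) At a complex place, $M_v(s)$ acts on the lowest $K$-type as a fixed isometry multiplied by
\[
C_v\prod_{i,j}\big(s/n+\nu_i-\nu'_j+\tfrac12|\kappa_i-\kappa'_j|\big)^{-1},
\]
where $C_v>0$ depends only on the ranks and the Haar measure.

(e) At a finite place, $\|M_v(s)\|$ is bounded below by a positive constant depending only on the levels of $\pi_v,\tau_v$. At any place, the operator which reverses the order of any number of blocks vanishes at no point.

(f) If one of $\pi_v,\tau_v$ is supercuspidal and has larger rank than the other, then $j_v(s)$ is a nonzero constant.
\end{proposition}

\begin{proof}
(a) The genuine Iwahori--Hecke algebra has the Bernstein presentation for the lattice $n\mathbf Z^r$ \cite{Sa,GGK}. Hence it is isomorphic to that of $GL_r$, compatibly with Satake parameters and parabolic induction. In both algebras $T_w^*=T_{w^{-1}}$ and $\Theta_y^*=T_{w_0}\Theta_{-w_0y}T_{w_0}^{-1}$, so the isomorphism preserves unitary modules. By \cite{BM} we obtain a unitary spherical representation of $GL_r(F_v)$, and the assertion follows from Tadi\'c's classification \cite{T}.

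(b) This is the Gindikin--Karpelevich formula \cite{Ga1}, together with $M(-\bar s)^*M(s)=1$.

(c) By the Maass--Selberg relation \cite[Chapter IV]{MW2}, for a fixed large $H$ and $x>0$,
\[
\frac{e^{2xH}\|f\|^2-e^{-2xH}\|M(s)f\|^2}{2x}+\frac{\operatorname{Im}\big(e^{2itH}\langle f,M(s)f\rangle\big)}{t}\ge0.
\]
The function $M(s)f$ takes values in the space $\tau\otimes\pi$. So the last term is absent if $\pi\perp\tau$. Both bounds follow.

(d) The cover splits, and this is the standard formula for complex groups \cite{Du}.

(e) Up to translation, the operator is the integral over the opposite unipotent radical $\overline U$. Let $f$ be supported on $P\mathcal K$ and fixed by $\mathcal K$, where $\mathcal K$ is a small congruence subgroup. The integral at the identity is $\operatorname{vol}(\overline U\cap\mathcal K)f(1)$, for all values of the parameters. At complex places use (d).

(f) By multiplicativity we may assume that both are unitary supercuspidal, of different ranks. The parabolic subgroup is not self-associate. So the operators are polynomial in $q_v^{\pm s/n}$, and the induced representation is always irreducible. See \cite[\S7.1]{Ca}, and \cite{BJ,L} for the extension of this theory to covers. Thus $j_v$ is a Laurent polynomial without zeros which is positive on the imaginary axis. Hence it is constant.
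\end{proof}

By (a), all our Euler products are $\asymp1$ on a right half plane depending only on the ranks. Let $\lambda=(\lambda_v)_{v\notin S}$ run over families of partitions, almost all empty. Put $q_\lambda=\prod q_v^{|\lambda_v|}$, and let $s_\lambda(\pi)=\prod s_{\lambda_v}(A_v(\pi))$ be the product of the Schur polynomials. Cauchy's identity gives
\begin{equation}\label{cauchy}
L(s,\pi,\tau)=\sum_\lambda s_\lambda(\pi)\overline{s_\lambda(\tau)}\,q_\lambda^{-s}
=\exp\sum_{v\notin S}\sum_{i\ge1}\frac{\tr A_v(\pi)^i\ \overline{\tr A_v(\tau)^i}}{i\,q_v^{is}}.
\end{equation}

\section{The Residual Representations}\label{res}

For $\pi=\tau$ both series in \eqref{cauchy} have nonnegative coefficients. Let $\sigma=\sigma(\tau)$ be their common abscissa of convergence. Since $|\det A_v(\tau)|=1$, we have $L(x,\tau,\tau)\ge\sum_v q_v^{-mx}$, as in \cite{Br}. Hence $\sigma\ge1/m$. By Landau's lemma $L(s,\tau,\tau)$ has a pole at $\sigma$, and so does $c(s,\tau,\tau)$.

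\begin{proposition}\label{pole}
Part (4) of Theorem \ref{th1} holds. For $\pi=\tau$, the operator $M(s)$ is holomorphic in $x\ge\sigma$ except for a simple pole at $\sigma$, and the pole of $L(s,\tau,\tau)$ at $\sigma$ is simple. The number $\sigma$ does not depend on $S$, and $|\alpha|<q_v^{\sigma/2}$ for $v\notin S$ and $\alpha\in A_v(\tau)$.
\end{proposition}

\begin{proof}
Suppose that $\pi\perp\tau$ have the same parameters outside $S$. Then $c(s,\pi,\tau)=c(s,\tau,\tau)$ has a pole at $\sigma>0$. By parts (b) and (e) of Proposition \ref{facts}, so does $M(s)$. This contradicts (c). Two distinct nonorthogonal irreducible spaces are isomorphic, and their sum contains an orthogonal isomorphic pair. This proves (4). In particular, distinct cuspidal representations are orthogonal.

Next we twist, as in \cite{LRS}. Choose a Hecke character $\chi$ of prime order not dividing $nm$, with $\chi_v=1$ for $v\in S$. The central characters show that $\tau\otimes\chi\ne\tau$. So the operator for the pair $(\tau\otimes\chi,\tau)$ is holomorphic in $x>0$. Its Euler product has no zeros in $x>\sigma$, and its components at $S$ are those for $(\tau,\tau)$. By (e), each $M_v(s)$ with $v\in S$ is holomorphic in $x>\sigma$. By (c), the poles of $M(s)$ for $(\tau,\tau)$ in $x>0$ are real and simple. Hence the pole of $c$ at $\sigma$ is simple, and each $M_v(s)$, $v\in S$, is holomorphic there too.

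Apply this to $S\cup\{v\}$, with abscissa $\sigma'$. On the spherical vector, $M_v(s)$ has a pole at $s=2\log_{q_v}\max|\alpha|$. Hence $\max|\alpha|<q_v^{\sigma'/2}$. So the local factor at $v$ converges at $\sigma'$, and $\sigma=\sigma'$.
\end{proof}

Fix $l\ge1$ and put $e_i=(i-\frac{l+1}2)\sigma$ for $1\le i\le l$. Multiply the Eisenstein series induced from $\tau[z_1]\otimes\dots\otimes\tau[z_l]$ by $\prod(z_i-z_{i+1}-\sigma)$. Its cuspidal constant term is a sum of operators $M(w,z)$, each a product of operators $M(z_i-z_j)$. By Proposition \ref{pole} and \cite[I.4.10]{MW2}, the result is holomorphic at $z=(e_l,\dots,e_1)$. Only the long element $w_0$ contributes there, since no other $w$ inverts all the simple roots. Its contribution is nonzero, by Proposition \ref{facts}(e) and because $c(i\sigma)\ne0$ for $i\ge2$.

The resulting exponent is $(e_1,\dots,e_l)$. By Langlands' criterion \cite[I.4.11]{MW2}, the residues are square integrable. Let $\mathcal E_l(\tau)$ be an irreducible summand of their span which is unramified outside $S$. Its parameters are $A_v(\tau)\otimes[l]_\sigma$.

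For $\eta>0$ define the meromorphic function
\[
R_\eta(s)=R_\eta(s,\pi,\tau)=\prod_{i\ge0}c(s+i\eta).
\]
Thus $R_\eta(s)/R_\eta(s+\eta)=c(s)$, and $R_1(s)=L(s,\pi,\tau)$.

\begin{proposition}\label{hol}
Let $\eta=\sigma(\tau)$ or $\eta=\sigma(\pi)$. If $\pi\ne\tau$, then $R_\eta$ is entire. If $\pi=\tau$, it is holomorphic except for at most simple poles at $0$ and $\eta$.
\end{proposition}

\begin{proof}
Since $c(s,\tau,\pi)=\overline{c(\bar s,\pi,\tau)}$, we may take $\eta=\sigma=\sigma(\tau)$. We examine a point $z_0$. By Propositions \ref{facts}(c) and \ref{pole}, we may assume that $\Re z_0<0$ if $\pi\ne\tau$, and that $\Re z_0<\sigma$ if $\pi=\tau$. In both cases
\begin{equation}\label{ne}
\Re z_0\ne\sigma(m+r)/2m.
\end{equation}
Take $l$ large, and put $s_0=z_0+e_l$ and $x_0=\Re s_0>0$. Near $s_0$, the function $R_\sigma(s-e_l)$ is $\prod_{i=1}^lc(s-e_i)$ times a holomorphic function.

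Form the Eisenstein series from $\pi[s]\otimes\tau[z_1]\otimes\dots\otimes\tau[z_l]$, with a section unramified outside $S$. Let $E(s)$ be its residue in $z$, taken as above. Its cuspidal constant terms are $f_0(s),\dots,f_l(s)$, where $f_0$ is holomorphic and $f_i(s)=M(s-e_i)f_{i-1}(s)$. The term $f_i(s)$ is induced from
\begin{equation}\label{exp}
\tau[e_1]\otimes\dots\otimes\tau[e_i]\otimes\pi[s]\otimes\tau[e_{i+1}]\otimes\dots\otimes\tau[e_l].
\end{equation}
By Proposition \ref{facts}(e), we can choose the section so that $f_l$ has a pole at $s_0$ of order at least that of $\prod c(s-e_i)$.

Let $h$ be the largest order of a pole of the $f_i$ at $s_0$, and suppose $h\ge1$. We claim that $\varphi=\lim_{s\to s_0}(s-s_0)^hE(s)$ vanishes.

Put $\beta=rx_0/(lm+r)$, so that $0<\beta<x_0$. Twisting $\varphi$ to be trivial on the positive scalars subtracts $\beta$ from the real parts of all exponents. If $f_i$ has a pole, then $i\ge1$ and $x_0-e_i\le\sigma$. Hence $e_j\ge x_0>\beta$ for all $j>i$. Cut \eqref{exp} into two nonempty parts. If the cut is to the left of $\pi$, the left part has negative total exponent, since $e_1+\dots+e_j\le0$. Otherwise the right part has positive total exponent. By Langlands' criterion, the twist of $\varphi$ is square integrable.

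Suppose $\varphi\ne0$, and fix $v\notin S$. Let $q_v^{u_\pi}$ and $q_v^{u_\tau}$ be the largest absolute values in $A_v(\pi)$ and $A_v(\tau)$. By unitarity, the real exponents of the parameter of $\varphi$ at $v$ are symmetric about $\beta$. The smallest is $-e_l-u_\tau$. So the largest is $e_l+u_\tau+2\beta$, and this can only be $x_0+u_\pi$. Therefore
\[
\Re z_0+u_\pi-u_\tau=2r\,\frac{\Re z_0+(l-1)\sigma/2}{lm+r}.
\]
By \eqref{ne}, the right hand side is an injective function of $l$. We choose $l$ so that the equation fails, and the claim follows.

Hence the leading coefficients of the $f_i$ must cancel. The data \eqref{exp} at $s_0$ are pairwise distinct unless $\pi=\tau$ and $s_0=e_p$ for some $p$. Outside this case no cancellation is possible, so no $f_i$ has a pole. In this case only the data for $i=p-1$ and $i=p$ coincide, so only these terms can have a pole of order $h$. They have at most simple poles, because $M$ is holomorphic at $0,2\sigma,3\sigma,\dots$ and has a simple pole at $\sigma$. So all the other $f_i$ are holomorphic. Thus $f_l$ is holomorphic unless $p=l$, that is $z_0=0$, and then its pole is at most simple.
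\end{proof}

\begin{proposition}\label{rat}
The number $\sigma(\tau)$ is rational. Write it as $a/b$ in lowest terms, and put $\delta=1/b$. For all $v\notin S$ we have $A_v(\tau)=A'_v\otimes[a]_\delta$, where $q_v^{-\delta/2}<|\alpha|<q_v^{\delta/2}$ for $\alpha\in A_v'$. In particular $a\mid m$ and $b\le m^2$. Moreover, for $x>\delta$,
\begin{equation}\label{small}
\sum_{v\notin S}\sum_{i\ge1}|\tr A_v'^{\,i}|^2\,i^{-1}q_v^{-ix}<\infty.
\end{equation}
\end{proposition}

\begin{proof}
Fix $v$, and fix an argument $\zeta$, $|\zeta|=1$, which occurs in $A_v(\tau)$. We work in the group ring $\mathbf Z[\mathbf R]$, writing $y^u$ for $q_v^u$. Let $f=\sum y^u$, summed over the elements $\zeta q_v^u$ of $A_v(\tau)$. Put $g=(y^{1/2}-y^{-1/2})f$.

Apply Proposition \ref{facts}(a) to $\mathcal E_l(\tau)$. It shows that $g[l]_\sigma$ is a sum of terms $y^{\beta+j/2}-y^{\beta-j/2}$ with $j\ge1$ and $|\beta|<\frac12$. So its coefficients are nonnegative at positive exponents and nonpositive at negative exponents. For $l$ large and $|u|\le\sigma$, the coefficient of $y^u$ is the sum of the coefficients of $g$ over the coset $u+(l-1)\sigma/2+\sigma\mathbf Z$. Every coset arises both from a positive $u$ and from a negative $u$. Hence all these sums vanish, and
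\[
(1-y)f=(1-y^\sigma)f_1,\qquad f_1\in\mathbf Z[\mathbf R].
\]
Differentiating at $y=1$ gives $f(1)=\sigma f_1(1)$. So $\sigma$ is rational.

Up to a power of $y$, the identity now reads $[b]_\delta f=[a]_\delta f_1$. Since $[a]_\delta$ and $[b]_\delta$ generate the unit ideal, $f=[a]_\delta f'$ with $f'\in\mathbf Z[\mathbf R]$. By Proposition \ref{pole}, the exponents of $f$ lie in $(-\sigma/2,\sigma/2)$. So those of $f'$ lie in $(-\delta/2,\delta/2)$. The $a$ translates of $f'$ therefore do not overlap, and $f'$ has nonnegative coefficients. This gives $A'_v$. The bound on $b$ follows from $a/b\ge1/m$. Finally, \eqref{small} follows from $|\tr A_v'^{\,i}|\le q_v^{-i(a-1)\delta/2}|\tr A_v(\tau)^i|$.
\end{proof}

We also need uniform bounds. The last step of the proof follows X. Li \cite{Li}.

\begin{proposition}\label{size}
Fix $S$, the ranks, and a bound for the levels. Let $T\ge2$ and $\|\pi\|,\|\tau\|\ll T$. If $\pi\ne\tau$, then for $x\ge0$,
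\begin{equation}\label{conv}
|c(s,\pi,\tau)|\ll(T+|t|)^{drm}.
\end{equation}
Fix $x_1>x_0>0$ and $\varepsilon>0$. If $\sigma(\pi)\le x_0$, then $L(x_1,\pi,\pi)\ll T^\varepsilon$.
\end{proposition}

\begin{proof}
For large $x$, \eqref{conv} is trivial. For bounded $x$ it follows from Proposition \ref{facts}(b)--(e). For $\pi=\tau$ we get the same bound multiplied by $1+|t|^{-1}$.

Let $x_2>x_0$ be fixed and put $\rho=(x_2-x_0)/2$. The function $c(s,\pi,\pi)$ is holomorphic on the disc $|s-x_2|\le\rho$. On its boundary, $|(s-x_2)^2-\rho^2|=2\rho|t|$. The maximum principle gives $c(x_2)\ll T^{dr^2}$. Multiplying finitely many such bounds, we get $\log L(x_2,\pi,\pi)\ll\log T$.

Now take $x_0<x_2<x_1$. In the series for $\log L(x_1,\pi,\pi)$, the terms with $q_v^i\le Y$ contribute $O_Y(1)$. The others contribute $O(Y^{x_2-x_1}\log T)$. Take $Y$ large.
\end{proof}

\section{A Family of Cuspidal Representations}\label{fam}

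\begin{proposition}\label{family}
Fix $r\ge2$, the set $S$, and $\varepsilon>0$. For large $T$ there is a set $\mathcal F$ of cuspidal representations of $G_r$, with
\[
|\mathcal F|\gg T^{dr^2+1-\varepsilon},
\]
such that each $\pi\in\mathcal F$ is unramified outside $S$ and satisfies $\|\pi\|\ll T$ and $\sigma(\pi)=1$. At each finite $v\in S$, the components $\pi_v$ are unramified twists of finitely many supercuspidal representations, independent of $T$.
\end{proposition}

\begin{proof}
We first choose a test function $f=\otimes f_v$. At infinity put $f_\infty(\exp Y)=T^{2dr^2}\phi(TY)$, where $\phi\ge0$ is a fixed bump function on the Lie algebra of $GL_r(\mathbf C)^d$.

Let $v\in S$ be finite; such places exist since $n\ge2$. Choose $j$ so large that the cover splits over $\mathcal K_v=1+\varpi^jM_r(\mathcal O_v)$, compatibly with the unipotent splittings. Choose a matrix $\beta$ over the residue field with irreducible characteristic polynomial, and a nontrivial additive character $\psi_0$ of that field. Let $f_v$ be the idempotent attached to the character $1+\varpi^jY\mapsto\psi_0(\tr\beta Y)$ of $\mathcal K_v$. Since $\beta$ lies in no proper parabolic subalgebra, this character is nontrivial on the intersection of $\mathcal K_v$ with the unipotent radical of every proper parabolic subgroup. So the image of $f$ consists of cusp forms. The $\pi_v$ with $\pi_v(f_v)\ne0$ are supercuspidal of bounded level. They therefore form finitely many classes up to unramified twist, and $\tr\pi_v(f_v)\ll1$.

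At one place $v_1\notin S$, let $f_{v_1}$ be the spherical function with Satake transform
\[
\prod_{b\le r^2}\prod_{i\ne j}(\alpha_i-q_{v_1}^{1/b}\alpha_j).
\]
By Proposition \ref{rat}, if $\pi(f)\ne0$ then $\sigma(\pi)$ has numerator $1$. So either $\sigma(\pi)=1$ or $\sigma(\pi)\le\frac12$. At all other places $f_v$ is the unit.

Put $Q=(\log T)^3$. Let $\mathcal P$ be the set of $v\notin S\cup\{v_1\}$ with $Q<q_v\le2Q$. For $v\in\mathcal P$, let $f'_v$ be the spherical function with Satake transform $\sum\alpha_i$. It is supported on the double coset of $\operatorname{diag}(\varpi^n,1,\dots,1)$, where it has absolute value $q_v^{-n(r-1)/2}$. Hence $\|f'_v\|_2\asymp1$.

Fix a small compact neighborhood $\Omega$ of the identity. Summing over an orthonormal basis of $\pi$, put
\[
w_\pi(f)=\int_\Omega\sum_\varphi|\pi(f)\varphi(g)|^2dg\le\|\pi(f)\|_{HS}^2.
\]
Let $f^0$ be the integral of $f$ over the positive scalars. By Parseval's identity, $\sum_\pi w_\pi(f)$ is the integral over $g\in\Omega$ of the squared $L^2$ norm of $h\mapsto\sum_{\gamma\in GL_r(F)}f^0(g^{-1}\gamma h)$.

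The terms of this sum have disjoint supports. Indeed, suppose that the supports for $\gamma$ and $1$ meet. At each finite place, $|\det|_v$ is constant on the support of $f_v$. It follows that $\gamma=1+O(1/T)$ at every archimedean place. The denominator of $\gamma$ is $O(Q^C)$, so $\gamma=1$ by the product formula. Thus $\sum_\pi w_\pi(f)$ is a fixed multiple of $\|f^0\|_2^2$. The same holds for $f*f'_v$ and for $\mathfrak zf*f'_v$, where $\mathfrak z$ lies in the center of the enveloping algebra.

Write $w_\pi=w_\pi(f)$, $W=T^{2dr^2-1}$ and $Y_\pi=\sum_{v\in\mathcal P}|\tr A_v(\pi)|^2$. Let $\chi_\pi$ be the infinitesimal character. We have shown that
\[
\sum w_\pi\asymp W,\qquad\sum w_\pi Y_\pi\asymp W|\mathcal P|,\qquad\sum w_\pi Y_\pi|\chi_\pi(\mathfrak z)|^2\ll W|\mathcal P|T^{2\deg\mathfrak z}.
\]
Let $\mathfrak z$ run over a set of generators. By Chebyshev's inequality, for a large constant $C$, the $\pi$ with $\|\pi\|\le CT$ contribute at least half of the second sum. Among them, those with $\sigma(\pi)\le\frac12$ satisfy, by Proposition \ref{size},
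\[
Y_\pi\ll Q^{0.6}\log L(0.6,\pi,\pi)\ll Q^{0.6}\log T=o(|\mathcal P|).
\]
So their contribution is negligible. Let $\mathcal F$ consist of the remaining $\pi$ with $\|\pi\|\le CT$ and $w_\pi\ne0$. Since $Y_\pi\ll Q^{r+1}$, we obtain $\sum_{\mathcal F}w_\pi\gg WT^{-\varepsilon}$.

It remains to bound $w_\pi\ll\|\pi_\infty(f_\infty)\|^2_{HS}$. Let $\Delta\ge0$ be the Casimir element of $U(r)^d$. For each $j$, the function $(1+T^{-2}\Delta)^jf_\infty$ has bounded $L^1$ norm. Hence $w_\pi\ll\tr\pi_\infty\big((1+T^{-2}\Delta)^{-2j}\big)$. At a complex place, the multiplicity of a $U(r)$-type in $\pi_v$ is at most the multiplicity of the weight $(\kappa_i)$ in that type. There are $O(Y^{r(r-1)/2})$ Gelfand--Tsetlin patterns of a given weight with entries at most $Y$ in absolute value. Each corresponding type has dimension $O(Y^{r(r-1)/2})$. Taking $j$ large, we get $w_\pi\ll T^{dr(r-1)}$. Therefore $|\mathcal F|\gg T^{dr^2+dr-1-\varepsilon}$, and $dr\ge2$.
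\end{proof}

\section{First Estimate of the Sum $I$}\label{first}

In this Section and the next we fix $\tau$, with $\sigma=\sigma(\tau)=a/b$, and we assume that $b\ge2$. Thus $\delta\le\frac12$. Fix $r>m$, take $\mathcal F$ from Proposition \ref{family}, and put $D=drm$. All estimates are uniform in $\pi\in\mathcal F$.

With $A'_v$ as in Proposition \ref{rat}, define
\[
\ell(s)=\prod_{v\notin S}\det\big(1-q_v^{-s}A'_v\otimes\overline{A_v(\pi)}\big)^{-1}=\sum_\lambda s_\lambda(A')\overline{s_\lambda(\pi)}\,q_\lambda^{-s}.
\]
By \eqref{small}, the equality $\sigma(\pi)=1$, and Cauchy--Schwarz, the series for $\log\ell$ converges absolutely for $x>(1+\delta)/2$.

Let $c$ and $R_\eta$ refer to the pair $(\tau,\pi)$, and put $e=(a-1)\delta/2$. Then
\begin{equation}\label{two}
R_1(s)=\prod_{i=0}^{a-1}\ell(s-e+i\delta),\qquad R_\sigma(s)=\prod_{i=0}^{b-1}\ell(s-e+i\delta).
\end{equation}
The first identity is the relation $A_v(\tau)=A'_v\otimes[a]_\delta$. For the second, both sides tend to $1$ as $x\to\infty$ and satisfy $R(s)/R(s+\sigma)=c(s)$. Both $R_1$ and $R_\sigma$ are entire, by Proposition \ref{hol}.

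The polynomials $\sum_{i<a}y^i$ and $\sum_{i<b}y^i$ generate the unit ideal of $\mathbf Z[y]$. Hence $\ell$ is a fixed finite product of integer powers of translates of $R_1$ and $R_\sigma$. In particular it is meromorphic.

By \eqref{fe} and Proposition \ref{facts}(d),(f),
\begin{equation}\label{P}
c(s)\,\overline{c(-\bar s)}=P(s),
\end{equation}
where $P$ is a polynomial of degree $2D$, with roots $O(T)$ and leading coefficient of absolute value $\asymp1$.

\begin{proposition}\label{ell}
There are constants $B,C_0>0$ with the following property. In the region $|t|\ge C_0T$ the function $\ell$ is holomorphic, and on each vertical strip it is bounded there by a fixed power of $|t|$. Moreover $|\ell(x+it)|\asymp|t|^{(1-2x)D/a}$ in this region, for each fixed $x\le-B$.
\end{proposition}

\begin{proof}
\emph{Crude bounds.} Call a meromorphic function $f$ tame if, for $s$ in any fixed vertical strip, the integral of $\big|\log|f|\big|$ over the unit disc about $s$ is $O(\log(T+|t|))$. If $f$ is also holomorphic on that disc, subharmonicity gives $|f(s)|\le(T+|t|)^{O(1)}$.

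By \eqref{conv}, the subharmonic function $u(s)=\log|c(s)(s+T)^{-D}|-C$ is nonpositive on $x\ge0$, for a suitable $C$. For a large fixed $x_1$ we have $|u(x_1+it)|\ll\log(T+|t|)$. For $0\le x\le x_1-1$, Poisson's inequality gives
\[
\frac1\pi\int|u(x+it')|\frac{(x_1-x)\,dt'}{(x_1-x)^2+(t-t')^2}\le|u(x_1+it)|.
\]
This proves the required estimate for $c$ in $x\ge0$, and \eqref{P} transfers it to $x\le0$. So $c$ is tame. Hence $R_1$, $R_\sigma$ and $\ell$ are tame.

\emph{Size on the left.} Let $\eta$ be $1$ or $\sigma$, and put $g(s)=R_\eta(s)/\overline{R_\eta(\eta-\bar s)}$. By \eqref{P},
\[
g(s)=P(s)g(s+\eta),\qquad|g(s)g(\eta-\bar s)|=1.
\]
Thus $|g|=1$ on $x=\eta/2$. On each line $x=\eta/2-i\eta$, with $i$ a positive integer, we get
\[
|g(s)|\ll(T+|t|)^{D(1-2x/\eta)}.
\]
Far to the left we have $|g|\asymp|R_\eta|$. The function $R_\eta$ is entire and tame. By Phragm\'en--Lindel\"of, the last bound therefore holds on every fixed strip far to the left.

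Choose $C_0$ so that $|P(s)|\asymp|t|^{2D}$ on fixed strips when $|t|\ge C_0T-1$. In this region put $h(s)=|g(s)||t|^{-D(1-2x/\eta)}$. Then $h(s+\eta)\asymp h(s)$, so $h\ll1$ on every fixed strip. Since $h(s)h(\eta-\bar s)=1$, it follows that $h\asymp1$. Hence $|R_\eta(s)|\asymp|t|^{D(1-2x/\eta)}$ far to the left.

Put $u(x)=\log|\ell(x+it)|-(1-2x)(D/a)\log|t|$. By \eqref{two}, what we have proved says that far to the left
\[
\sum_{i<a}u(x+i\delta)=O(1),\qquad\sum_{i<b}u(x+i\delta)=O(1).
\]
As $a$ and $b$ are coprime, $u(x)=O(1)$. This is the last assertion.

\emph{Holomorphy.} Fix $t$ in the region, and put $\mathcal D(y)=\sum_x\operatorname{ord}_{x+it}(\ell)\,y^{x-1/2}$. By the previous step this is a finite sum. By \eqref{two},
\[
\sum_x\operatorname{ord}_{x+it}(c)\,y^x=\mathcal D(y)\,[a]_\delta\,(y^{1/2}-y^{-1/2}).
\]
By \eqref{P}, the left hand side changes sign under $y\mapsto y^{-1}$. So $\mathcal D(y)=\mathcal D(y^{-1})$. In other words, the divisor of $\ell$ on this line is symmetric about $x=\frac12$.

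Now $\ell$ is holomorphic and nonzero for $x>(1+\delta)/2$. So the formula
\[
\ell(s)=R_1(s+e)\prod_{i=1}^{a-1}\ell(s+i\delta)^{-1}
\]
shows that $\ell$ is holomorphic for $x>(1-\delta)/2$. By symmetry it has no pole on the line. The polynomial bound follows from tameness.
\end{proof}

We now define the sum $I$. Put
\[
K=T^{dr^2+1/2},\qquad t_0=K^{a/D},\qquad X=K^{2+\varepsilon}.
\]
Since $r>m$, we have $t_0/T\to\infty$. Let
\[
V(y)=\frac1{2\pi i}\int_{(1)}y^{-z}e^{z^2}\frac{dz}z=\frac1{2\sqrt\pi}\int_{\log y}^\infty e^{-u^2/4}du.
\]
Then $0<V(y)\ll_\kappa y^{-\kappa}$ for all $\kappa\ge0$. Set
\[
I(\pi)=\sum_\lambda s_\lambda(A')\overline{s_\lambda(\pi)}\,q_\lambda^{B-it_0}V(q_\lambda/X),\qquad I=\sum_{\pi\in\mathcal F}|I(\pi)|^2.
\]

We have $I(\pi)=\frac1{2\pi i}\int\ell(-B+it_0+z)X^ze^{z^2}dz/z$, along a line far to the right. Truncate at $|\operatorname{Im}z|=t_0/2$, and move the remaining segment to $\Re z=-1$. By Proposition \ref{ell}, the tails and the horizontal segments are exponentially small in $t_0^2$. We obtain
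\[
I(\pi)=\ell(-B+it_0)+O(K^{3+2B}X^{-1}).
\]
The first term has absolute value $\asymp K^{1+2B}$, and dominates the second. Therefore
\begin{equation}\label{low}
I\gg|\mathcal F|\,K^{2+4B}.
\end{equation}

\section{Second Estimate of the Sum $I$}\label{second}

On sequences indexed by $\lambda$, use the inner product with weight $q_\lambda^BV(q_\lambda/X)$. Put $u_\pi=(s_\lambda(\pi))$ and $u'=(s_\lambda(A')q_\lambda^{-it_0})$. Then $I(\pi)=\langle u',u_\pi\rangle$. Bounding the norm of the Gram matrix by its largest row sum, we get
\begin{equation}\label{bes}
I\le\|u'\|^2\max_{\pi\in\mathcal F}\sum_{\pi'\in\mathcal F}|\langle u_\pi,u_{\pi'}\rangle|.
\end{equation}
By \eqref{small} and Proposition \ref{size},
\[
\|u'\|^2\ll X^{B+\delta+\varepsilon},\qquad\|u_\pi\|^2\ll X^{B+1+\varepsilon}L(1+\varepsilon,\pi,\pi)\ll X^{B+1+\varepsilon}T^\varepsilon.
\]
For $\pi\ne\pi'$, the function $L(s,\pi,\pi')=c(s,\pi,\pi')L(s+1,\pi,\pi')$ is holomorphic in $x>0$. For $x\ge\varepsilon$ it is $\ll T^\varepsilon(T+|t|)^{dr^2}$, by Proposition \ref{size} and Cauchy--Schwarz. Hence
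\[
\langle u_\pi,u_{\pi'}\rangle=\frac1{2\pi i}\int_{(B+\varepsilon)}L(z-B,\pi,\pi')X^ze^{z^2}\frac{dz}z\ll X^{B+\varepsilon}T^{dr^2+\varepsilon}.
\]
Substitute these bounds in \eqref{bes}, and use $\delta\le\frac12$. This gives
\begin{equation}\label{up}
I\ll T^{O(\varepsilon)}K^{1+4B}\big(K^2+|\mathcal F|T^{dr^2}\big).
\end{equation}

Comparing \eqref{low} and \eqref{up}, we find
\[
1\ll T^{O(\varepsilon)}\big(K/|\mathcal F|+T^{dr^2}/K\big)\ll T^{-1/2+O(\varepsilon)}.
\]
This is false for small $\varepsilon$ and large $T$. We have proved

\begin{proposition}\label{int}
For every cuspidal representation $\tau$ of $G_m$, the number $k=\sigma(\tau)$ is an integer.
\end{proposition}

\section{Proofs of the Theorems and the Conjecture of Suzuki}\label{last}

\subsection{The poles}
Part (4) of Theorem \ref{th1} was proved in Proposition \ref{pole}. Part (1), apart from $k\mid n$, follows from Propositions \ref{rat} and \ref{int}. Since $k$ is an integer,
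\[
L(s,\pi,\tau)=\prod_{i=0}^{k-1}R_k(s+i).
\]
So Proposition \ref{hol} gives part (2), on replacing $\tau$ by $\widehat\tau$. If $\pi=\tau$, the $i$-th factor has at most simple poles at $-i$ and $k-i$. These $2k$ points are distinct. With Proposition \ref{pole}, this gives part (3).

\subsection{On the Conjecture of Suzuki}
We prove that $k\mid n$, and we prove Theorem \ref{th2}. The comparison of local and global Fourier coefficients below follows the method of \cite[\S II.2]{KP} and \cite{S}.

Put $\Pi=\mathcal E_l(\tau)$ and $r=lm$, and fix $v\notin S$. For $1\le h\le r$, let $U_h$ be the unipotent radical of type $(r-h+1,1,\dots,1)$. Let $\psi_h$ be the restriction to $U_h$ of the Whittaker character. Write $\varphi_h$ for the corresponding Fourier coefficient of $\varphi\in\Pi$, and $J_h$ for the corresponding Jacquet module of $\Pi_v$. The global depth is the largest $h$ for which some $\varphi_h\ne0$. The local depth is the largest $h$ for which $J_h\ne0$.

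These depths are equal. Clearly $J_h=0$ implies $\varphi_h=0$. For the converse we prove the following by induction on $h$: if $\xi\in\Pi_v$ and $(\xi\otimes\xi')_h(1)=0$ for all $\xi'\in\Pi^v$, then $\xi$ has zero image in $J_h$.

For $h=1$ this is weak approximation. Write $U_{h+1}=CU_h$, where $C$ is a column of length $r-h$, and assume the hypothesis for $h+1$. Then $(\xi\otimes\xi')_{h+1}(\gamma)=0$ for all $\gamma\in GL_{r-h}(F)$ close to $1$ at $v$. So the Fourier coefficients of $(\xi\otimes\xi')_h$ along $C$ vanish at all rational characters close to $\psi_{h+1}$ at $v$. Let $\xi_1$ be the average of $\xi$ against $\psi_{h+1}^{-1}$ over a large compact open subgroup of $C(F_v)$. It follows that $(\xi_1\otimes\xi')_h(1)=0$ for all $\xi'$. By induction $\xi_1$ vanishes in $J_h$, so $\xi$ vanishes in $J_{h+1}$.

The global depth $h$ is divisible by $m$. This is clear if $h=r$. If $h<r$, then $\varphi_h$ is invariant under $C(\A)$. So $\Pi$ has a nonzero constant term of type $(r-h,h)$, and its cuspidal support forces $m\mid h$.

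The parameter of $\Pi_v$ is $A'_v\otimes[kl]_1$. Its $m/k$ segments are pairwise unlinked, by the bound on $A'_v$. By the Hecke algebra isomorphism and Zelevinsky's irreducibility criterion, $\Pi_v$ is fully induced from $m/k$ theta representations of rank $kl$. A theta representation is generic exactly when its rank is at most $n$, and in rank $n$ its Whittaker model is unique \cite{Ga2,K1}. Its Jacquet modules are tensor products of theta representations. So in rank $kl$ its depth is $\min(kl,n)$. The Leibniz rule for derivatives (see \cite{GWZ} for covers) shows that $\Pi_v$ has depth $(m/k)\min(kl,n)$.

Taking $l=n$, we find that $m$ divides $mn/k$. Hence $k\mid n$. Taking $l=n/k$, we find that the depth equals $r$. So $\epsilon(\tau)=\mathcal E_{n/k}(\tau)$ is globally generic. The uniqueness of the Whittaker model of $\epsilon(\tau)_v$ is inherited from the inducing data. This proves Theorem \ref{th2}.

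\subsection{The Kazhdan--Patterson covers}
In the classification of \cite{BD}, a cover of $GL_r$ is determined up to isomorphism by a quadratic form. The Kazhdan--Patterson covers have $Q_c=\sum_{i<j}y_iy_j+c(\sum y_i)^2$, while $G_r$ has $-\sum y_i^2$. We have
\[
2Q_c-(2c+1)\Big(\sum y_i\Big)^2=-\sum y_i^2.
\]
The $N$-fold cover attached to $2Q_c$ is the push-out of $GL_r^{(n)}(\A)$ along an injection $\mu_n\to\mu_N$. So $G_r$ is the Baer sum of this push-out and of the pull-back, by the determinant, of the cover of $\A^\times$ with cocycle $(x,y)_N^{-2c-1}$. We normalize the isomorphism to match the standard lifts of $\operatorname{diag}(x,1,\dots,1)$.

In this cover of $\A^\times$, the lifts of $F^\times$ and $\A^{\times n}$ generate a closed cocompact subgroup which meets $\mu_N$ trivially. Choose a smooth genuine function $\theta$, left invariant under this subgroup, with $\theta(1)\ne0$.

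Let $\pi$ be a cuspidal representation of $GL_r^{(n)}(\A)$, and take $\varphi\in\pi$ with $\varphi(1)\ne0$. Then $\varphi(g)\theta(\det g)$ is a nonzero cusp form on $G_r$. Outside a large finite set it has the same Hecke eigenvalues as $\varphi$, because the spherical Hecke algebras are supported where $\det g\in\mathcal O_v^\times F_v^{\times n}$. Projecting to an irreducible summand gives a cuspidal representation of $G_r$ with the same parameters as $\pi$ outside that set. Parts (1)--(3) of Theorem \ref{th1} involve only these parameters. This completes the proof of Theorem \ref{th1}.

\subsection{The local integral for $r\ge nm$}
Now $F$ is local, $|n|_F=1$, and we keep the conventions of \cite{G2}. For a spherical Whittaker function $W$ and a partition $\lambda$, put $w(\lambda)=\delta_B^{-1/2}(\varpi^\lambda)W(\varpi^\lambda)$. By the Iwasawa decomposition, the integrals in \eqref{gin} and in Theorem \ref{th3} are both given by
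\begin{equation}\label{Z}
\sum_\lambda w_\pi(\lambda)\overline{w_\tau(\lambda)}\,q^{-s|\lambda|},
\end{equation}
summed over partitions with at most $\min(r,nm)$ parts.

Choose $\tau_1$ in general position, of rank $m_1$, with $n(m+m_1)>r$. For real $u$, let $\tau_u$ be induced from $\tau$ and $\tau_1|\cdot|^u$. We claim that as $u\to\infty$, the value $w_{\tau_u}(\lambda)$ tends to $w_\tau(\lambda)$ if $\lambda$ has at most $nm$ parts, and to $0$ otherwise.

Twisting by an unramified character of order $n$ does not change $\epsilon(\tau)$. By uniqueness, $W_\tau$ is therefore supported where the valuation of the determinant is divisible by $n$. The same holds for $W_{\tau_1}$, and such blocks commute in the cover. So $W_\tau(g_1)W_{\tau_1}(g_2)|g_2|^u$ defines a spherical Whittaker function on the cover of the Levi subgroup of the parabolic $P=MU$ of type $(nm,nm_1)$.

Extend this function to a spherical vector $f_u$ in the representation induced from the opposite parabolic. For large $u$ that representation is irreducible, and so it is $\epsilon(\tau_u)$. Hence $W_{\tau_u}$ is proportional to the Jacquet integral $\int_Uf_u(yg)\psi^{-1}(y)dy$. At $g=\varpi^\lambda=\operatorname{diag}(t_1,t_2)$, this integral equals
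\[
\delta_P(g)\int_U|t_2|^u|m_2(y)|^uf_0(gy)\psi^{-1}(gyg^{-1})\,dy.
\]
Here $m_2(y)$ is the second block in the Iwasawa decomposition of $y$ with respect to the opposite parabolic. We have $|m_2(y)|\le1$, with equality exactly when $y$ is integral. By dominated convergence, the limit is $0$ unless $t_2=1$, and then it is $\delta_P^{1/2}(g)W_\tau(t_1)$. At $g=1$ the limit is $1$. This proves the claim.

Apply \eqref{gin} to $\pi$ and $\tau_u$, and let $u\to\infty$ in each coefficient of the power series in $q^{-s}$. Each coefficient is a finite sum. The left hand side tends to \eqref{Z}. The additional parameters of $\tau_u$ tend to zero, so the right hand side tends to $L(\pi\times\tau,ns-\frac{n-1}2)$. This proves Theorem \ref{th3}.

\end{document}
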